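\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[A density gap in subspaces of $L^1$]{A density gap for unrectifiable sets of codimension one in subspaces of $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that in every finite dimensional subspace of $L^1$, for example in $\ell_1^n$, a set of codimension one whose lower Hausdorff density is close enough to one is rectifiable.
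\end{abstract}
\maketitle

\section{Introduction}

In Euclidean space, rectifiability can be read off from the measure of small balls. Normalize the Hausdorff measure $\cH^m$ by the gauge $(\diam/2)^m$. Then a set $E$ with $\cH^m(E)<\infty$ is $m$-rectifiable if and only if
\begin{equation}\label{one}
\lim_{r\to0}\frac{\cH^m(E\cap B(x,r))}{r^m}=1\quad\text{for }\cH^m\text{-a.e. }x\in E.
\end{equation}
This is the theorem of Besicovitch, Marstrand and Mattila \cite{Bes,Mar,Mat75}. Preiss \cite{Pr} proved that any positive finite limit suffices, and even that it is enough for the lower and upper densities to be close.

Kirchheim \cite{Ki} showed that rectifiable sets satisfy \eqref{one} in every metric space. The converse holds for $m=1$ by Preiss and Ti\v ser \cite{PT}. For $m\ge2$ it is a long-standing problem \cite[Problem 4.13]{Bad}, already in finite dimensional normed spaces. The Euclidean proof shows that $E$ is almost symmetric about its own points. That step uses strict convexity, and Wilson \cite{Wi} has treated strictly convex norms. For polyhedral norms the symmetry fails: a monotone staircase in $\ell_1^2$ is isometric to a line. The closest result in that setting is Lorent's theorem \cite{Lo} that a measure on $\ell_\infty^3$ is rectifiable if all small balls centred on its support have mass \emph{exactly} $r^2$. See \cite{DM} for the related question of whether the dimension must be an integer.

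Here we solve the problem in codimension one for all norms which embed in $L^1$, with no assumption of smoothness or strict convexity. The solution comes with a gap.

\begin{thm}\label{main}
Let $X$ be a normed space of dimension $n\ge3$ which is linearly isometric to a subspace of $L^1$, and let $m=n-1$. There exists $\gamma=\gamma(X)>0$ such that every Borel set $E\subset X$ with $\cH^m(E)<\infty$ and
\begin{equation}\label{low}
\liminf_{r\to0}\frac{\cH^m(E\cap B(x,r))}{r^m}\ge1-\gamma\quad\text{for }\cH^m\text{-a.e. }x\in E
\end{equation}
is $m$-rectifiable.
\end{thm}

The constant is obtained by compactness and is not explicit. The argument does not cover $2\le m\le n-2$, or norms such as that of $\ell_\infty^n$. In the last section we deduce the answer in all dimensions $m$ for three dimensional subspaces of $L^1$.

\subsubsection*{Notation}
Throughout, $X$ is as in Theorem \ref{main} and $m=n-1$. We fix an auxiliary Euclidean structure on $X$.
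\begin{itemize}
\item $B(x,r)$ is the closed ball of the norm $\|\cdot\|$.
\item $\nu_{x,r}(Y):=r^{-m}\nu(x+rY)$, and $d$ is a metric for the weak convergence of Radon measures.
\item For a linear hyperplane $V$, $\lambda_V$ is Lebesgue measure on $V$ with $\lambda_V(B(0,r))=r^m$. These measures are called \emph{flat}.
\item $K(z):=e^{-\|z\|}/m!$.
\item $c,C$ are positive constants which may change from line to line.
\end{itemize}

\section{Preliminaries}

\subsubsection*{The norm}
Since $X$ embeds in $L^1$, there is a finite measure $\rho$ on the Euclidean unit sphere of $X^*$ with
\[
\|z\|=\int|\theta(z)|\,d\rho(\theta);
\]
see \cite{Bo}. We take $\rho$ to be carried by a set containing one point of each antipodal pair. If $\theta$ is an atom of $\rho$, we call $\ker\theta$ a \emph{crease}. Put
\[
N'(z):=\int\sgn\theta(z)\,\theta\,d\rho(\theta)\in X^*.
\]
This function is bounded and odd, and $N'(z)z=\|z\|$. At any $z$ with $\rho\{\theta:\theta(z)=0\}=0$, it is continuous and equals the derivative of the norm.

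\subsubsection*{Regular measures}
For $0\le\gamma\le\frac12$, let $\cU_\gamma$ consist of the Radon measures $\nu$ with $0\in\supp\nu$ such that
\[
\nu(Y)\le(\diam Y/2)^m\quad\text{and}\quad\nu(B(x,r))\ge(1-\gamma)r^m
\]
for all Borel sets $Y$, all $x\in\supp\nu$ and all $r>0$. For $\nu\in\cU_0$, balls centred on the support have mass exactly $r^m$. Hence $\int K\,d\nu=1$ and $\int\|z\|K\,d\nu=m$. A family of measures is \emph{invariant} if, together with $\nu$, it contains $\nu_{x,r}$ for all $x\in\supp\nu$ and $r>0$.

\subsubsection*{Some standard facts}
\begin{enumerate}
\item The sets $\cU_\gamma$ are compact and decrease to $\cU_0$ as $\gamma\to0$. Weak convergence in $\cU_\gamma$ implies local Hausdorff convergence of the supports.

\item Let $E$ satisfy \eqref{low}, let $\mu=\cH^m|_E$, and let $T(x)$ be the set of limit points of $\mu_{x,r}$ as $r\to0$. For $\mu$-a.e.\ $x$, $T(x)$ is a nonempty compact subset of $\cU_\gamma$ and $d(\mu_{x,r},T(x))\to0$.

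Indeed, by \cite[2.10.18]{Fe}, for a.e.\ $x$ one has $\mu(Y)\le(1+o(1))(\diam Y/2)^m$ for small sets $Y\ni x$. By Egorov's theorem this bound and \eqref{low} are uniform on sets of nearly full measure, and one blows up at density points of those sets, as in \cite[Lemma 14.7]{Mat}.

Moreover, by \cite[Theorem 14.16]{Mat}, for a.e.\ $x$ the family $T(x)$ is invariant up to constant factors. These factors necessarily lie in $[1-\gamma,(1-\gamma)^{-1}]$.

\item If $\nu\in\cU_0$ is supported in a hyperplane $V$, or is invariant under translations by $V$, then $\nu=\lambda_V$. In the first case $\nu\le\lambda_V$. In the second, letting $r\to0$ in $\nu(B(0,r))=r^m$ gives $\nu\ge\lambda_V$. In both cases the two measures agree on every $B(0,r)$, so they are equal.

Consequently, if $\nu\in\cU_0$ charges a translate of $V$, then $\nu_{x,r}\to\lambda_V$ at the density points $x$ of that translate.

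\item Given $R,\zeta>0$, the following holds for all small $\eta>0$. Suppose $d(\mu_{x,r},\cU_0)<\eta$ for all $x\in A$ and $r\le1$. Fix such $x,r$ and a measure $\nu\in\cU_0$ with $d(\mu_{x,r},\nu)<\eta$. Then every point of $r^{-1}(A-x)\cap B(0,R)$ is within $\zeta$ of $\supp\nu$. Conversely, $z\in\supp\nu\cap B(0,R)$ is within $\zeta$ of $r^{-1}(A-x)$ provided $\mu(B(x+rz,\zeta r)\setminus A)\le\sqrt\eta\,r^m$. Both statements follow from the lower bounds on the mass of balls.
\end{enumerate}

Our substitute for symmetry is that a ball cannot have most of its mass on one side of its centre.

\begin{lem}\label{median}
Let $\nu\in\cU_0$, $x\in\supp\nu$ and $r>0$. Let $\phi(s)$ be $e^{-s/r}$ or $(1-s/r)_+^2$, and put $dw=-\phi'(\|z-x\|)\,d\nu(z)$. For $\rho$-a.e.\ $\theta$, each of the half-spaces $\{\pm\theta(z-x)\ge0\}$ carries at least half of $w$. In particular, if $\theta$ is an atom of $\rho$, then
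\begin{equation}\label{half}
\nu\{z\in B(x,r):\pm\theta(z-x)\ge0\}\ge c\,r^m .
\end{equation}
\end{lem}

\begin{proof}
For a Borel set $\Theta$, let $N_t(z)=\int|\theta(z-x)+t1_\Theta(\theta)|\,d\rho$. By the triangle inequality in $L^1(\rho)$, the set $\{N_t\le s\}$ has diameter at most $2s$. Its measure is therefore at most $s^m$, with equality when $t=0$. So $\int\phi(N_t)\,d\nu$ is maximal at $t=0$. Taking the right derivative gives
\[
\int_\Theta\big(w\{\theta(z-x)\ge0\}-w\{\theta(z-x)<0\}\big)\,d\rho(\theta)\ge0 .
\]
Since $\Theta$ is arbitrary, this proves the claim for one sign. The left derivative gives the other. The second choice of $\phi$ gives \eqref{half}.
\end{proof}

\section{A gap for regular measures which stay away from the creases}

Throughout this section, $\cT\subset\cU_0$ is a nonempty compact invariant family which does not contain $\lambda_V$ for any crease $V$.

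Let $\nu\in\cT$. Subspaces of codimension two are $\nu$-null, so only countably many linear hyperplanes have positive measure. By Fact (3), none of them is a crease. Thus
\begin{equation}\label{null}
\theta(z)\ne0\quad\text{for }\rho\otimes\nu\text{-a.e. }(\theta,z).
\end{equation}
Define a linear map $M(\nu):X\to X$, functionals $f_\theta(\nu)\in X^*$ and a number $\omega(\nu)$ by
\begin{gather*}
M(\nu)e:=\int z\,(N'(z)e)\,K(z)\,d\nu(z),\\
f_\theta(\nu):=\int\sgn\theta(z)\,N'(z)\,K(z)\,d\nu(z),\qquad
\omega(\nu):=\int|\theta\wedge f_\theta(\nu)|\,d\rho(\theta).
\end{gather*}
By \eqref{null}, $M$ and $\omega$ are continuous on $\cT$. The trace of $M(\nu)$ is $m$.

Let $\cF\subset\cU_0$ be the set of measures whose support is the graph of a $(\Lambda-1)$-Lipschitz function defined on a whole hyperplane. Here graphs are Euclidean, and $\Lambda=\Lambda(X)\ge2$ is determined in the proof of Lemma \ref{stair}.

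\begin{thm}\label{gap}
The family $\cT$ contains a flat measure, and there is $\omega_0>0$ such that $\omega\ge\omega_0$ on the flat measures in $\cT$. Every $\nu\in\cT$ with
\[
\limsup_{R\to\infty}\omega(\nu_{0,R})>0
\]
belongs to $\cF$ and satisfies $\omega(\nu)\ge\omega_0$.
\end{thm}

The proof takes four lemmas. The first blows up a divergence free matrix field, as in the rectifiability theory of varifolds \cite{DDG}.

\begin{lem}\label{tangent}
Let $\nu\in\cT$. For $\nu$-a.e.\ $x$ there is a hyperplane $V_x$ with $\nu_{x,r}\to\lambda_{V_x}$ as $r\to0$. The map $M_x:=M(\lambda_{V_x})$ is a projection onto $V_x$, and
\begin{equation}\label{div}
\int D\varphi(x)M_xe\,d\nu(x)=0\qquad(\varphi\in C_c^\infty(X),\ e\in X).
\end{equation}
\end{lem}

\begin{proof}
Put $k_r(z)=N'(z)K(z/r)$. By Lemma \ref{median} and \eqref{null}, $\int k_r(z-x)\,d\nu(z)=0$ for every $x\in\supp\nu$. As $k_r$ is odd,
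\[
\iint(\varphi(z)-\varphi(x))\,k_r(z-x)e\,d\nu(z)\,d\nu(x)=0.
\]
Dividing by $r^{m+1}$ and using Taylor's formula, we get
\[
\int D\varphi(x)M(\nu_{x,r})e\,d\nu(x)=O(r).
\]
Let $x\mapsto M_x$ be a weak* limit in $L^\infty(\nu)$ of $x\mapsto M(\nu_{x,r})$ along a sequence $r\to0$. It has trace $m$ and satisfies \eqref{div}.

Let $x$ be a Lebesgue point of this field, and let $V_x$ be the range of $M_x$. Rescaling \eqref{div} shows that every limit point $\nu'$ of $\nu_{x,r}$ is invariant under translations by $V_x$. For $v\in V_x$, integration by parts then gives
\[
M(\nu')v=-\int z\,\partial_vK\,d\nu'=v.
\]
Hence $M(\nu_{x,r})M_x\to M_x$ boundedly a.e., and so $M_x^2=M_x$. The rank of a projection is its trace, so $\dim V_x=m$. By Fact (3), $\nu'=\lambda_{V_x}$. By continuity, $M_x=M(\lambda_{V_x})$.
\end{proof}

\begin{lem}\label{flat}
If $\lambda_V\in\cT$, then $\omega(\lambda_V)>0$.
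\end{lem}

\begin{proof}
Fix $e\notin V$ and put $g(t)=\int K(v+te)\,d\lambda_V(v)$, so that $g(0)=1$. Each function $e^{-s|\theta(z)|}$ with $s>0$ is positive definite, and hence so is $K$. The Fourier transform of $g$ is a multiple of the restriction of $\widehat K$ to a line. It is therefore nonnegative and not identically zero. Consequently
\begin{equation}\label{drop}
g(t)\le1-ct^2\quad\text{for small }t.
\end{equation}

Suppose that $\omega(\lambda_V)=0$, so that $f_\theta(\lambda_V)=d_\theta\theta$ for a.e.\ $\theta$ and some scalars $d_\theta$. Write $\mathbb E$ for expectation with respect to the probability measure $K\lambda_V$. For a.e.\ $\theta$, the variable $\theta(v)$ has an even log-concave density $q_\theta$, which is maximal at $0$. Integration by parts gives $f_\theta(\lambda_V)v_0=2q_\theta(0)\theta(v_0)$ for $v_0\in V$. Thus $d_\theta=2q_\theta(0)$.

Put $\Delta=\|v+te\|-\|v\|$. For $b\in\RR$,
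\[
\mathbb E\big(|\theta(v)+b|-|\theta(v)|\big)=2\int_0^{|b|}(|b|-s)q_\theta(s)\,ds\le q_\theta(0)b^2 .
\]
Therefore
\[
\mathbb E\Delta\le\frac{t^2}2\int d_\theta\,\theta(e)^2\,d\rho=\frac{t^2}2\,\mathbb E(N'(v)e)^2=\frac12\mathbb E\Delta^2+o(t^2).
\]
It follows that $g(t)=\mathbb Ee^{-\Delta}\ge1-o(t^2)$, contrary to \eqref{drop}.
\end{proof}

The next lemma lets the shape of a measure at infinity constrain all of its chords.

\begin{lem}\label{mono}
Let $\nu\in\cT$, and suppose that $\nu_{0,R_j}\to\nu_\infty$ with $R_j\to\infty$. For $\rho$-a.e.\ $\theta$, the functional $f=f_\theta(\nu_\infty)$ satisfies
\begin{equation}\label{monotone}
\theta(x'-x)\,f(x'-x)\ge0\qquad\text{for all }x,x'\in\supp\nu.
\end{equation}
\end{lem}

\begin{proof}
By separability it suffices to treat one pair $x,x'$. Put $\nu_j=\nu_{0,R_j}$, $x_j=x/R_j$ and $x_j'=x'/R_j$. By Lemma \ref{median} and \eqref{null}, for a.e.\ $\theta$ and all $j$,
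\[
\int\sgn\theta(z-x_j)K(z-x_j)\,d\nu_j=0=\int\sgn\theta(z-x_j')K(z-x_j')\,d\nu_j .
\]
By symmetry we may assume that $\theta(x'-x)>0$. Then $\sgn\theta(z-x_j')\le\sgn\theta(z-x_j)$, whence
\[
\int\sgn\theta(z-x_j)\,R_j\big(K(z-x_j')-K(z-x_j)\big)\,d\nu_j(z)\ge0 .
\]
The integrands are bounded by $CK$. Let $z$ be a point where $\theta(z)\neq0$ and the norm is differentiable. Evaluated along any sequence $z_j\to z$, the integrands converge to
\[
\sgn\theta(z)\,\big(N'(z)(x'-x)\big)K(z).
\]
For a.e.\ $\theta$ such points have full $\nu_\infty$-measure, by \eqref{null}. So the integrals converge to $f(x'-x)$.
\end{proof}

\begin{lem}\label{stair}
Suppose that $\nu\in\cT$ satisfies \eqref{monotone} for some linearly independent $\theta,f\in X^*$. Then $\nu\in\cF$, and $\omega(\nu)=\omega(\lambda_V)$ for some $\lambda_V\in\cT$.
\end{lem}

\begin{proof}
\emph{Step 1: reduction to a curve.} Let $U=\ker\theta\cap\ker f$. The image of $\supp\nu$ under $(\theta,f)$ is a monotone subset of $\RR^2$. So it lies on a complete monotone curve, which we parametrize by $s=\theta+f$. Lifting this curve, we obtain a Lipschitz map $\Gamma:\RR\to U^\perp$ with $\Gamma(0)=0$ and $\supp\nu\subset\Gamma(\RR)+U$.

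Blowing up \eqref{monotone} gives $\theta f\ge0$ on $V_x$. Thus $(\theta,f)$ does not map $V_x$ onto $\RR^2$, which means that $U\subset V_x$. So $M_xu=u$ for $u\in U$, and by \eqref{div} the measure $\nu$ is $U$-invariant. In the coordinates $z=\Gamma(s)+u$ we have $d\nu=w(s)\,ds\,du$, with $w$ bounded because of the upper mass bound.

For $t\in X/U$, $t\neq0$, put
\[
H(t)=\int_UK(t+u)\,du,\qquad\Phi(t)=\Big(\int_\RR H(st)\,ds\Big)^{-1}.
\]
The function $H$ is log-concave by Pr\'ekopa's theorem. The function $\Phi$ is continuous, even and homogeneous of degree one.

For a.e.\ $s$ with $w(s)>0$, blowing up at $x=\Gamma(s)$ gives $V_x=\RR\Gamma'(s)+U$ and $w(s)=\Phi(\Gamma'(s))$. By \eqref{null} for $\lambda_{V_x}$, we may differentiate $1/\Phi$ at $\Gamma'(s)$ under the integral sign. Comparing the result with the definition of $M_x$ yields
\[
w(s)M_xe\equiv\big(D\Phi(\Gamma'(s))e\big)\,\Gamma'(s)\pmod U.
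\]
Test \eqref{div} with products of a function of $s$ and a function of $u$. It follows that $1_{\{w>0\}}D\Phi(\Gamma')$ equals a constant functional $\alpha$ a.e. Since $\nu\ne0$, we have $\alpha\ne0$. Hence $w>0$ a.e.\ and $\supp\nu=\Gamma(\RR)+U$.

By homogeneity $\alpha(\Gamma')=\Phi(\Gamma')$. We reparametrize $\Gamma$ by $\alpha$, so that
\[
\alpha(\Gamma')=\Phi(\Gamma')=1,\qquad d\nu=ds\,du.
\]

\emph{Step 2: convexity of $\Phi$.} This is Busemann's theorem in Ball's form \cite{Ba}. We recall the usual proof because we need the case of equality.

Let $\Phi(t)=\Phi(t')=1$ and $\bar t=(t+t')/2\ne0$. For $0<q<\frac12$, define $a(q),b(q)$ by
\[
\int_0^aH(st)\,ds=\int_0^bH(st')\,ds=q.
\]
Put $\xi=b/(a+b)$ and $h=2ab/(a+b)$. Then $h\bar t=\xi at+(1-\xi)bt'$, so
\begin{gather*}
H(h\bar t)\ge H(at)^\xi H(bt')^{1-\xi}=(a')^{-\xi}(b')^{\xi-1},\\
h'=2\xi^2a'+2(1-\xi)^2b'\ge2(\xi a')^\xi\big((1-\xi)b'\big)^{1-\xi}.
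\end{gather*}
Thus $H(h\bar t)h'\ge2\xi^\xi(1-\xi)^{1-\xi}\ge1$. Integrating in $q$ gives $\Phi(\bar t)\le1$, so $\Phi$ is a norm. If $\Phi(\bar t)=1$, then $\xi\equiv\frac12$ and $a\equiv b$, and so $H(t)=H(t')=H(\bar t)$.

By convexity $|\alpha|\le\Phi$. Also, $\Phi$ is comparable to the Euclidean norm on $U^\perp$, with constants depending only on $X$. So $\Gamma$ is a graph of bounded slope over the direction dual to $\alpha$. Therefore $\nu\in\cF$ for a suitable $\Lambda(X)$.

\emph{Step 3: straightening the curve.} The values of $\Gamma'$ lie in the segment $\{\Phi=\alpha=1\}$. Let $t,t'$ be the extreme points of their essential range, and let $V=\RR t+U$. Since $\cT$ is closed, $\lambda_V\in\cT$. If $t=t'$, then $\nu=\lambda_V$ and we are done.

Otherwise $\Phi(\bar t)=1$, so $H(t)=H(t')=H(\bar t)$. The functions $K(t+\cdot)$, $K(t'+\cdot)$ and $K(\bar t+\cdot)$ on $U$ then give equality in the Pr\'ekopa--Leindler inequality. By Dubuc's theorem \cite{Du}, the first two are translates of each other. Adding a vector of $U$ to $t'$, we may assume that $\|t+u\|=\|t'+u\|$ for all $u\in U$. Then $\|\bar t+u\|\le\|t+u\|$, and equality holds because $H(\bar t)=H(t)$.

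Put $e=t'-t$. We have shown that the norm is constant on each segment $[t+u,t+u+e]$. Equality in the triangle inequality of $L^1(\rho)$ shows that, for $\rho$-a.e.\ $\vartheta$, the functional $\vartheta$ changes sign on none of these segments.

Let $\pi$ be the projection onto $V$ along $e$. Every $z\in\supp\nu$ has the form $s(t+\xi e)+u$ with $\xi\in[0,1]$ and $u\in U$. By homogeneity,
\[
\|z\|=\|\pi z\|\quad\text{and}\quad\vartheta(z)\vartheta(\pi z)\ge0 .
\]
Since $d\nu=ds\,du$ and $\Phi(t)=1$, we also have $\pi_\#\nu=\lambda_V$. By \eqref{null}, $\sgn\vartheta(z)=\sgn\vartheta(\pi z)$ for $\rho\otimes\nu$-a.e.\ $(\vartheta,z)$. Hence $f_\vartheta(\nu)=f_\vartheta(\lambda_V)$ for a.e.\ $\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By Lemma \ref{tangent}, the flat measures in $\cT$ form a nonempty compact set. By Lemma \ref{flat}, $\omega$ has a positive minimum $\omega_0$ on it.

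If $\limsup\omega(\nu_{0,R})>0$, there is a limit $\nu_\infty$ as in Lemma \ref{mono} with $\omega(\nu_\infty)>0$. Then $\theta$ and $f_\theta(\nu_\infty)$ are independent for a set of $\theta$ of positive measure. Lemmas \ref{mono} and \ref{stair} finish the proof.
\end{proof}

\section{Sets which come close to a crease}

Theorem \ref{gap} says nothing near a crease. There we argue differently: leaving the crease forces the projected density up at first order, and conservation of mass limits how often this can happen.

\begin{prop}\label{trap}
For every crease $V$ there is $\delta=\delta(V)>0$ with the following property. Let $\mu=\cH^m|_E$ be finite, and let $E$ satisfy \eqref{low} with $\gamma\le\delta$. If
\[
\liminf_{r\to0}d(\mu_{x,r},\lambda_V)<\delta
\]
on a set of positive $\mu$-measure, then $E$ is not purely $m$-unrectifiable.
\end{prop}

Let $V=\ker y$, where $y$ is an atom of $\rho$ of mass $\kappa$. Write $D(p,r)$ for balls in $V$ and $dp$ for $d\lambda_V(p)$. Given $e$ with $y(e)=1$, put $\ell(v)=N'(v)e$ for $v\in V$. This function is bounded, odd, homogeneous of degree zero and continuous a.e.\ on $V$. Moreover,
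\begin{equation}\label{kink}
\|v+te\|\ge\|v\|+t\ell(v)+\kappa|t|\qquad(v\in V,\ t\in\RR).
\end{equation}

For $\tau>0$, let $\phi_\tau(s)=c\tau^{-m}(1-s/\tau)_+^2$, normalized by $\int\phi_\tau(\|v\|)\,dv=1$. Let $w_\tau(v)=-\phi_\tau'(\|v\|)$. The vector $\int v\,\ell(v)w_\tau(v)\,dv\in V$ does not depend on $\tau$. By integration by parts, adding $v_0\in V$ to $e$ adds $v_0$ to this vector. We can therefore fix $e$ so that
\begin{equation}\label{moments}
\int\ell\,w_\tau\,dv=0,\qquad\int v\,\ell\,w_\tau\,dv=0 .
\end{equation}
Let $P$ be the projection onto $V$ along $e$, and let
\[
Z=\{z:\|Pz\|\le36,\ |y(z)|\le1\}.
\]

\begin{lem}\label{loss}
There is $c_0>0$ such that for every $\beta>0$ there is a smooth even probability density $\psi$ on $V$, supported in $D(0,1)$ and at least $c_0$ on $D(0,\frac15)$, with the following property.

Let $\eps>0$ be small enough, depending on $\beta$. Let $\nu\in\cU_0$ satisfy $|y|\le\eps$ on $S:=Z\cap\supp\nu$, and put $g=\psi*P_\#(\nu|_Z)$. Then:
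\begin{enumerate}
\item[(i)] every point of $D(0,34)$ is within $C\eps$ of $P(S)$;
\item[(ii)] $g\ge1-\beta\eps$ on $D(0,30)$;
\item[(iii)] if $y$ oscillates by at least $\eps/10$ on $S\cap P^{-1}D(0,25)$, then $g\ge1+c_0\eps$ on some ball $D(q_0,\frac1{20})$ with $\|q_0\|\le26$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (i) fails with $C=i$ and $\eps\le i^{-2}$ for every $i$. Since $0\in P(S)$, there is a point of $D(0,34)$ at distance exactly $h=i\eps$ from $P(S)$. Let $Px$, with $x\in S$, be a nearest point. Any limit of the measures $\nu_{x,h}$ is supported in $V$ and misses an open ball of $V$. This contradicts Fact (3), and (i) follows.

Fix a smooth even probability density $\chi$, supported in $D(0,\frac12)$ and positive on $D(0,\frac14)$. Take $\psi=\chi*\phi_\tau(\|\cdot\|)$ with $\tau$ small. In the rest of the proof, $c$ and $C$ do not depend on $\tau$.

It suffices to prove (ii) and (iii) along a subsequence of any given sequence $(\nu_i,\eps_i)$ which satisfies the hypothesis and has $\eps_i\to0$. By (i) and the exact mass of balls, $P_\#(\nu_i|_Z)\to\lambda_V$ in the interior of $D(0,34)$. So we may assume that, over $D(0,33)$, the images of $\nu_i|_Z$ under $z\mapsto(Pz,y(z)/\eps_i)$ converge to $dq\otimes\pi_q$. Here $\pi_q$ is a probability measure on $[-1,1]$, whose mean we call $u(q)$. Put
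\[
G_i=\phi_\tau(\|\cdot\|)*P_\#(\nu_i|_Z),\qquad L(p)=\min_t\int w_\tau(q-p)\int|s-t|\,d\pi_q(s)\,dq .
\]

If $x\in S_i$ and $\|Px\|\le32$, then $\int\phi_\tau(\|z-x\|)\,d\nu_i(z)=1$. By \eqref{kink} and Taylor's formula,
\[
G_i(Px)\ge1+\int_Zw_\tau(v)\big(t\ell(v)+\kappa|t|\big)\,d\nu_i(z)-O_\tau(\eps_i^2),
\]
where $v=P(z-x)$ and $t=y(z-x)$. Hence, if $p_i\in P(S_i)$ and $p_i\to p\in D(0,31)$, then by the first identity in \eqref{moments},
\begin{equation}\label{first}
\liminf_i\frac{G_i(p_i)-1}{\eps_i}\ge\int w_\tau(v)\ell(v)u(p+v)\,dv+\kappa L(p).
\end{equation}

The restriction $p_i\in P(S_i)$ can be dropped. Indeed, the $G_i$ are uniformly semiconcave, because the norm is convex and $\phi_\tau$ is nonincreasing and $C^{1,1}$. By (i) and separation, each point of $D(0,31)$ is a convex combination of points of $P(S_i)$ within distance $3C\eps_i$ of it. Passing to such a combination costs only $O_\tau(\eps_i^2)$. The same argument bounds $(G_i-1)/\eps_i$ from below on $D(0,31)$, so Fatou's lemma applies to $g_i=\chi*G_i$.

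By \eqref{moments} and Taylor's formula for $\chi$,
\[
|\chi*(w_\tau\ell)|\le C\int w_\tau\|v\|^2dv\le C\tau.
\]
Therefore, for $p_i\to p$ in $D(0,30)$,
\begin{equation}\label{second}
\liminf_i\frac{g_i(p_i)-1}{\eps_i}\ge-C\tau+\kappa\,(\chi*L)(p).
\end{equation}
This proves (ii) once $C\tau<\beta$.

Now assume the hypothesis of (iii). Subdividing a segment and using (i), we find $x_i,x_i'\in S_i$ with
\[
\|Px_i\|\le26,\qquad\|Px_i-Px_i'\|\le\tfrac1{100},\qquad y(x_i)-y(x_i')\ge c\eps_i .
\]
We may assume that $Px_i\to q_0$. Put $D=D(q_0,\frac1{40})$ and
\[
W(p,q)=\iint|s-s'|\,d\pi_p(s)\,d\pi_q(s').
\]
Apply \eqref{half} at $x_i$ and $x_i'$, with opposite signs and a small fixed radius. This gives $\int_D\int_DW\ge c$.

The function $W$ satisfies the triangle inequality. Dividing each segment $[p,q]$ into $k=\lceil1/\tau\rceil$ equal parts, we get
\[
c\le k^{m+1}\int_D\int_{\|v\|\le1/(20k)}W(p,p+v)\,dv\,dp .
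\]
On the other hand $w_\tau\ge c\tau^{-m-1}$ on $D(0,\tau/2)$, so
\[
L(p)\ge c\tau^{-2m-1}\iint_{D(p,\tau/2)^2}W.
\]
Integrating in $p$ and combining the last two estimates gives $\int_{D(q_0,1/20)}L\ge c$. Thus $\chi*L\ge c$ on $D(q_0,\frac1{10})$. For small $\tau$, (iii) follows from \eqref{second}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{trap}]
We choose small parameters $\beta,\eps,\eta,\delta$ in this order. The constants $c,c_1,C$ below do not depend on them. Let $r_j=10^{-4}2^{-j}$ and $Z_0=\{z:\|Pz\|\le3,\ |y(z)|\le1\}$.

Apply Facts (1) and (2) and Egorov's theorem, and then rescale about a density point. We may thus assume that there is a compact set $A\subset E\cap Z_0$ with
\[
d(\mu,\lambda_V)<\delta,\quad\mu(Z_0\setminus A)<\delta,\quad d(\mu_{x,r},\cU_0)<\eta\ \ (x\in A,\ r\le1).
\]
Let $\psi$ be given by Lemma \ref{loss}, and put $\psi_j=r_j^{-m}\psi(\cdot/r_j)$. Define
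\[
F_j=P_\#(\mu|_{Z_0})*\psi_j*\psi_{j+1}*\cdots,\qquad\text{so that}\qquad F_j=\psi_j*F_{j+1}.
\]
Call a pair $(p,j)$ with $p\in D(0,2)$ and $j\ge0$ \emph{good} if
\begin{enumerate}
\item[(G1)] $P(A)$ meets $D(p,r_j)$;
\item[(G2)] $y$ oscillates by at most $\eps r_j$ on $A\cap P^{-1}D(p,20r_j)$;
\item[(G3)] $\mu\big((Z_0\setminus A)\cap P^{-1}D(p,20r_j)\big)\le\eta r_j^m$.
\end{enumerate}
Otherwise call it \emph{bad}. For small $\delta$, all pairs $(p,0)$ are good and $|F_0-1|\le\beta\eps$ on $D(0,1)$.

\emph{Claim.} Let $(p,j-1)$ be good and let $p'\in D(p,r_{j-1})\cap D(0,2)$. Then $(p',j)$ satisfies (G1), and $F_j(p')\ge1-4\beta\eps$. If $(p',j)$ violates (G2), then $F_j\ge1+c_1\eps$ on a ball of radius $r_j/40$ contained in $D(p',32r_j)$.

To see this, take $x\in A$ with $Px\in D(p,r_{j-1})$, and take $\nu\in\cU_0$ within $\eta$ of $\mu_{x,r_j}$. By (G2), (G3) and Fact (4), Lemma \ref{loss} applies to $\nu$ with $3\eps$ in place of $\eps$. For small $\eta$,
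\[
\big(P_\#(\mu|_{Z_0})*\psi_j\big)(Px+r_jq)\ge g(q)-\beta\eps\qquad(\|q\|\le30).
\]
The probability density $\psi_{j+1}*\psi_{j+2}*\cdots$ is supported in $D(0,r_j)$ and gives mass at least $c$ to $D(0,r_j/40)$. For small $\beta$, the three assertions now follow from (i), (ii) and (iii) respectively, together with Fact (4). This proves the claim.

Call a bad pair $(p,j)$ \emph{primary} if there is no bad pair $(p',i)$ with $i<j$ and $\|p-p'\|\le100r_i$. Start from a bad pair $(q,k)$ with $\|q\|\le\frac12$, and pass repeatedly to such earlier bad pairs. We end at a primary pair $(p,j)$ with $q\in D(p,200r_j)$, and then $\|p\|\le0.6$.

By the Vitali covering lemma, there is a family $\mathcal P$ of these primary pairs such that the balls $D(p,200r_j)$ are disjoint and the balls $D(p,1000r_j)$ cover all such $q$. If $(p,j)\in\mathcal P$, then $(p,j-1)$ is good. By the claim, $(p,j)$ violates (G2) or (G3).

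By disjointness, the pairs violating (G3) contribute at most $\delta/\eta$ to $\sum_{\mathcal P}r_j^m$.

For the other pairs we use a random walk. Let $p_0$ be uniform on $D(0,1)$, and let the increments $p_{j+1}-p_j$ be independent with densities $\psi_j$. Each $p_j$ has density one on $D(0,0.9)$, and $F_j(p_j)$ is a martingale. Stop it at the first $j$ for which $(p_j,j)$ is bad.

By the claim, the stopped martingale is at least $1-4\beta\eps$. Its mean is at most $1+\beta\eps$. By Doob's inequality, it reaches $1+c_1\eps$ with probability at most $5\beta/c_1$.

Let $(p,j)\in\mathcal P$ violate (G2), and consider the event that $p_j$ lies in the ball provided by the claim. This event has probability $(r_j/40)^m$. On it, for every $i<j$,
\[
\|p_i-p\|\le2r_i+32r_j\le100r_i .
\]
Since $(p,j)$ is primary, the walk is not stopped before time $j$. So the stopped martingale reaches $1+c_1\eps$. On this event we also have $\lim_ip_i\in D(p,34r_j)$, so the events for different pairs are disjoint. Altogether,
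\[
\sum_{(p,j)\in\mathcal P}r_j^m\le C\beta+\delta/\eta .
\]

We make the right side so small that the balls $D(p,1000r_j)$ miss a subset $G\subset D(0,\frac12)$ of positive measure. For $p\in G$, all pairs $(p,j)$ are good. By (G1), (G2) and compactness, there is exactly one $x(p)\in A$ with $Px(p)=p$. By (G2), the map $p\mapsto x(p)$ is locally Lipschitz on $G$. Its image is a rectifiable subset of $E$. This subset has positive measure because it projects onto $G$.
\end{proof}

\section{The step from tangent measures to the set}

The next lemma is a codimension one variant of the Marstrand--Mattila criterion \cite[Chapter 16]{Mat}; compare also Bate \cite{Bate}. We need it with a fixed small error, so we include a proof.

\begin{lem}\label{separate}
There is $\eta=\eta(X)>0$ with the following property. If $\mu=\cH^m|_E$ is finite and
\[
\limsup_{r\to0}d(\mu_{x,r},\cF)<\eta
\]
on a set of positive $\mu$-measure, then $E$ is not purely $m$-unrectifiable.
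\end{lem}

\begin{proof}
In this proof balls and distances are Euclidean. A point at height $h$ above a $(\Lambda-1)$-Lipschitz graph has distance between $h/\Lambda$ and $h$ from it. Put $C_1=200\Lambda^3$, $s_0=(1000\Lambda C_1)^{-1}$ and $\zeta=s_0/2$.

Suppose that $E$ is purely unrectifiable. By Egorov's theorem and rescaling, we may assume that there is a compact set $A\subset E\cap B(0,2)$ with $0\in A$, $\mu(B(0,2)\setminus A)<\eta^2$, and $d(\mu_{x,r},\cF)<\eta$ for $x\in A$, $r\le1$. By Fact (4), there is a graph $\Sigma_0$ through $0$ such that, inside $B(0,1)$, each of $A$ and $\Sigma_0$ is within $\zeta$ of the other.

By the Besicovitch--Federer theorem \cite[Theorem 18.1]{Mat}, $A$ has a null projection along a direction arbitrarily close to the vertical of $\Sigma_0$. Apply the weak type maximal inequality to the projection of $\mu|_{B(0,2)\setminus A}$. This yields a line $l$ in that direction which misses $A$, passes within $(100\Lambda)^{-1}$ of $0$, and satisfies
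\[
\mu\{z\in B(0,2)\setminus A:\dist(z,l)\le r\}\le\eta r^m\qquad(r>0).
\]
Fact (4) now gives:
\begin{itemize}
\item[$(\star)$] If $x\in A\cap B(0,1)$ and $\dist(x,l)\le r\le\frac1{10}$, there is a $(\Lambda-1)$-Lipschitz graph $\Sigma$ through $x$ such that, inside $B(x,r)$, each of $A$ and $\Sigma$ is within $\zeta r$ of the other.
\end{itemize}
Let $I\subset l$ be the segment of length $\frac12$ centred at the point nearest to $0$. Its endpoints lie on opposite sides of $\Sigma_0$, at distance at least $4\Lambda s_0$ from $A$.

An \emph{$s$-path} is a path joining these endpoints which stays within $C_1s$ of $I$ and at distance at least $s$ from $A$. For small $s$, the segment $I$ is an $s$-path. We claim that if there is an $s$-path with $s\le s_0$, then there is a $2s$-path. All uses of $(\star)$ below have $r=10C_1s$, so that $\zeta r\le s/(10\Lambda)$.

Cut the $s$-path into pieces of diameter at most $s/2$, at points $z_0,\dots,z_k$. If $\dist(z_i,A)\ge4\Lambda s$, put $z_i'=z_i$. Otherwise apply $(\star)$ at a point of $A$ nearest to $z_i$, and let $z_i'$ be obtained by moving $z_i$ vertically away from $\Sigma$ by $5\Lambda^2s$. In both cases $\dist(z_i',A)\ge4\Lambda s$, and the segment $[z_i,z_i']$ stays at distance at least $s/(2\Lambda)$ from $A$.

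If $[z_i',z_{i+1}']$ stays at distance at least $2s$ from $A$, use it as a piece of the new path. Otherwise apply $(\star)$ at a point of $A$ within $2s$ of this segment. The route from $z_i'$ through $z_i$ and $z_{i+1}$ to $z_{i+1}'$ is too far from $A$ to meet $\Sigma$. So $z_i'$ and $z_{i+1}'$ lie on the same side of $\Sigma$, at heights at least $3\Lambda s$.

Join them over the segment between their projections, interpolating the height above $\Sigma$ linearly. This arc stays within $C_1s$ of $z_i$ and at distance at least $2s$ from $A$. The claim follows.

Iterating, we obtain an $s$-path with $s_0<s\le2s_0$. It lies in $B(0,1)$ and crosses $\Sigma_0$, so it comes within $\zeta<s$ of $A$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

Condition \eqref{low} passes to Borel subsets. So if the theorem fails, there are purely unrectifiable sets $E_j$, of positive finite measure, which satisfy \eqref{low} with $\gamma_j\to0$. Put $\mu^j=\cH^m|_{E_j}$.

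There are only countably many creases. By Proposition \ref{trap} and Lemma \ref{separate}, we can choose $x_j\in E_j$ so that Fact (2) holds for $T_j:=T(x_j)$, and
\begin{itemize}
\item $d(T_j,\lambda_V)\ge\delta(V)$ for every crease $V$ with $\delta(V)\ge\gamma_j$;
\item some element of $T_j$ has distance at least $\eta$ from $\cF$.
\end{itemize}
Along a subsequence, $T_j$ converges in the Hausdorff metric to a compact family $\cT$. By Facts (1) and (2), $\cT\subset\cU_0$ and $\cT$ is invariant. It contains no $\lambda_V$ with $V$ a crease, so Theorem \ref{gap} applies.

Hence $\cT$ contains a flat measure $\lambda$ with $\omega(\lambda)\ge\omega_0$. It also contains a measure outside $\cF$. By Theorem \ref{gap}, a suitable rescaling of that measure is an element of $\cT$ with $\omega<\omega_0/4$.

We conclude with Preiss's connectedness argument \cite{Pr}. Extend $\omega$ continuously to all Radon measures, and put $\Omega_j(r)=\omega(\mu^j_{x_j,r})$. This is a continuous function of $r$. Choose $t_j>0$ such that
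\[
\mu^j_{x_j,t_j}\to\lambda\qquad\text{and}\qquad\sup_{r\le t_j}d(\mu^j_{x_j,r},T_j)\to0 .
\]
For large $j$ we have $\Omega_j(t_j)>\omega_0/2$, while $\Omega_j(r)<\omega_0/2$ for some arbitrarily small $r$. Let $s_j$ be the largest $r<t_j$ with $\Omega_j(r)=\omega_0/2$. Along a subsequence, $\mu^j_{x_j,s_j}$ converges to some $\nu\in\cT$, and $\omega(\nu)=\omega_0/2$.

We must have $t_j/s_j\to\infty$, since otherwise $\nu$ would be a rescaling of $\lambda$, and hence equal to $\lambda$. So for every $R\ge1$,
\[
\omega(\nu_{0,R})=\lim_j\Omega_j(Rs_j)\ge\omega_0/2 .
\]
Theorem \ref{gap} now gives $\omega(\nu)\ge\omega_0$, a contradiction.\qed

\section{Applications to three dimensional spaces}

The spaces covered by Theorem \ref{main} are those whose dual unit ball is a zonoid \cite{Bo}. They include $\ell_p^n$ for $1\le p\le2$, all $\ell_1$-sums of normed lines and planes, and all subspaces of these. In dimension three, the unit ball may for instance be an octahedron, a cuboctahedron, or a double cone over any symmetric convex disc. In that dimension, $m=2$ was the only case not covered by general results on metric spaces. We thus obtain a complete statement.

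\begin{cor}
Let $X$ be a three dimensional subspace of $L^1$. There is $\gamma>0$ such that, for every $m\in\{1,2,3\}$ and every Borel set $E\subset X$ with $\cH^m(E)<\infty$, the following are equivalent:
\begin{enumerate}
\item[(a)] $E$ is $m$-rectifiable;
\item[(b)] $E$ satisfies \eqref{one};
\item[(c)] $E$ satisfies \eqref{low}.
\end{enumerate}
\end{cor}

\begin{proof}
Kirchheim's theorem \cite{Ki} shows that (a) implies (b), and (b) trivially implies (c). It remains to show that (c) implies (a). For $m=1$, lower density greater than $3/4$ almost everywhere implies rectifiability \cite{PT}. The case $m=2$ is Theorem \ref{main}. For $m=3$, every subset of $X$ is rectifiable.
\end{proof}

\end{document}
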